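\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RInd}{RInd}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\pr}[2]{\langle #1,#2^\vee\rangle}

\begin{document}

\title[Frobenius kernel cohomology in bad characteristic]
{Good filtrations on the cohomology of first Frobenius kernels in bad characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
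Let $G$ be a simple, simply connected algebraic group in characteristic $p$, with first Frobenius kernel $G_1$. A conjecture going back to Donkin asserts that the $G_1$-cohomology of an induced module has a good filtration after untwisting. We prove this in all degrees for every bad prime $p$. More generally, we prove it for the Ext groups from any Weyl module to any induced module, and we determine the total multiplicities in the filtration. We deduce these results from a parity theorem for Frobenius twists. For $p=2$ the proof is uniform in the type and uses a symmetry of canonical bases. For $p=3$ and $p=5$ it uses rank one reductions and Levi subgroups.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $G$ be a simple, simply connected algebraic group over an algebraically closed field $k$ of characteristic $p>0$. Each dominant weight $\lambda$ labels an {\em induced module} $\nabla(\lambda)$ and a {\em Weyl module} $\Delta(\lambda)$, both with Weyl's character $\chi(\lambda)$. A {\em good filtration} of a $G$-module $M$ is a filtration whose factors are induced modules, and we write $(M:\nabla(\nu))$ for the multiplicities. Let $G_1$ be the kernel of the Frobenius map, whose cohomology is the restricted cohomology of the Lie algebra of $G$. We will study the $G$-modules
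\begin{equation}
\label{def-H}
H^i(\mu,\lambda):=\Ext^i_{G_1}(\Delta(\mu),\nabla(\lambda))^{(-1)},
\end{equation}
where $(-1)$ removes one Frobenius twist.

Donkin conjectured that Frobenius kernel cohomology preserves good filtrations. Van der Kallen~\cite{vdK} showed that this is false for arbitrary coefficient modules with a good filtration. The case of induced modules remained open; see \cite[II.12]{Jan} and \cite{BNP2}. For the first Frobenius kernel, it is the statement that $H^i(0,\lambda)$ has a good filtration for all $i$ and $\lambda$.

When $p$ exceeds the Coxeter number $h$, this is known from the work of Friedlander--Parshall~\cite{FP}, Andersen--Jantzen~\cite{AJ} and Kumar--Lauritzen--Thomsen~\cite{KLT}. For small primes it has been verified one degree at a time: for $i=1$ by Jantzen~\cite{Jan1}, for $i=2$ by Bendel--Nakano--Pillen~\cite{BNP2} and Wright~\cite{Wr}, and for $i=3$, under restrictions on $p$, in~\cite{BNP3}.

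We settle the conjecture for all {\em bad} primes. These are $p=2$ in every type other than $A$, $p=3$ in the exceptional types, and $p=5$ in type $E_8$. For a weight $\lambda$, put
\begin{equation}
\label{def-d}
d(\lambda)=\sum_{\alpha>0}\left\lfloor \frac{\pr{\lambda+\rho}{\alpha}}{p}\right\rfloor,
\qquad
\epsilon(\lambda)=\sum_{\alpha>0}\pr{\lambda}{\alpha},
\end{equation}
where the sums run over the positive roots and $\rho$ is half their sum.

\begin{theorem}
\label{thm:main}
Suppose that $p$ is bad for $G$. Then $H^i(\mu,\lambda)$ has a good filtration for all dominant $\lambda,\mu$ and all $i\geq 0$. In particular, so does $H^i(G_1,\nabla(\lambda))^{(-1)}$.
\end{theorem}

We derive Theorem~\ref{thm:main} from the following statement about $G$ itself.

\begin{theorem}
\label{thm:parity}
Suppose that $p$ is bad for $G$. For all dominant $\lambda,\mu,\nu$,
\[
\Ext^i_G\big(\Delta(\mu),\nabla(\lambda)\otimes\nabla(\nu)^{(1)}\big)=0
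\]
unless $i\equiv d(\lambda)+d(\mu)+\epsilon(\nu)\pmod 2$.
\end{theorem}

The total multiplicities can then be read off from characters. Let $\psi^p$ be the operation on characters that multiplies every weight by $p$, and define integers $c^\lambda_{\mu,\nu}$ by
\[
\chi(\mu)\,\psi^p\chi(\nu)=\sum_\lambda c^\lambda_{\mu,\nu}\,\chi(\lambda).
\]

\begin{cor}
\label{cor:mult}
Suppose that $p$ is bad for $G$. Then $\nabla(\nu)$ occurs in $H^i(\mu,\lambda)$ only if $i\equiv d(\lambda)+d(\mu)+\epsilon(\nu) \pmod 2$, and
\[
\sum_{i\geq0}\big(H^i(\mu,\lambda):\nabla(\nu)\big)=|c^\lambda_{\mu,\nu}|.
\]
\end{cor}

\begin{rem}
Good filtrations on Ext groups for $G_1$ were obtained by Parshall and Scott~\cite{PS} for large $p$, using Lusztig's character formula. For good primes below $h$, the cohomology with trivial coefficients is studied in~\cite{BNPP} under geometric hypotheses. Neither method applies to bad primes. Two other conjectures of Donkin are known to fail at the bad prime $2$ for $G_2$~\cite{BNPS}.

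Our proofs also give the three results above in types $A$, $B$ and $D$ in every characteristic; see Theorem~\ref{thm:two} and Proposition~\ref{prop:ABD}. Apart from these and two auxiliary cases, we do not treat good primes. We make no claim about higher Frobenius kernels.
\end{rem}

Section~\ref{sec:prelim} collects the background. In Section~\ref{sec:parity} we show that parity implies good filtrations, and that it is enough to check parity for the fundamental tilting modules. Characteristic two is treated in Section~\ref{sec:two} and the odd bad primes in Section~\ref{sec:odd}. The proofs of the results above are completed in Section~\ref{sec:final}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Basics}
\label{sec:basics}

In order to include Levi subgroups, we allow $G$ to be connected reductive with simply connected derived group in this section and in Section~\ref{sec:adm}. We follow~\cite{Jan}. The root system is $\Phi$, the Weyl group is $W$, and $B$ is the Borel subgroup of the negative roots, with unipotent radical $U$. The simple roots $\alpha_i$ and fundamental weights $\omega_i$ are numbered as in Bourbaki. We write $\hgt$ for the height, $\lambda^*=-w_0\lambda$, and $\gamma^+$ for the dominant element of $W\gamma$. The indecomposable tilting module of highest weight $\lambda$ is $T(\lambda)$. Objects attached to a standard Levi subgroup $L$ carry the subscript $L$.

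Modules are finite dimensional. Let $\cD$ be the derived category of complexes of rational $G$-modules with finite dimensional total cohomology. We use the following standard facts.

\begin{enumerate}
\item[(F1)] $\Ext^i_G(\Delta(\mu),\nabla(\lambda))$ is $k$ if $i=0$ and $\mu=\lambda$, and is zero otherwise. A module $M$ has a good filtration if and only if $H^1(G,M\otimes\nabla(\nu))=0$ for all $\nu$. Good filtrations pass to direct summands, cokernels of injections, tensor products and restrictions to Levi subgroups~\cite[II.4.13--4.24]{Jan}.

\item[(F2)] If $\Ext^i_B(\eta,\eta')\neq0$ for weights $\eta,\eta'$, then $\eta'\leq\eta$ and $i\leq\hgt(\eta-\eta')$~\cite[II.4.10]{Jan}. Hence, if a $G$-module $M$ has no weight $>\mu$, then $\Hom_G(\Delta(\mu),M)=M_\mu$ and $\Hom_G(M,\nabla(\mu))=M_\mu^*$, and the corresponding higher Ext groups vanish.

\item[(F3)] Let $G$ be semisimple. The Steinberg module $\St_r=\nabla((p^r-1)\rho)$ is a self-dual tilting module. By Kempf's theorem, $M\otimes\St_r$ has a good filtration for any given $M$ once $r$ is large. With $\St=\St_1$, the functor $Y\mapsto\St\otimes Y^{(1)}$ is fully faithful on $\cD$. It sends $\nabla(\lambda)$ to $\nabla((p-1)\rho+p\lambda)$, and likewise for Weyl modules~\cite[II.3.19, II.10.5]{Jan}.
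\end{enumerate}

\begin{defn}
An object $X\in\cD$ has {\em parity $e$ at $\mu$} if
\[
\Hom(\Delta(\mu),X[i])=0\quad\text{unless}\quad i\equiv d(\mu)+e\pmod 2.
\]
It has {\em parity $e$} if this holds at every dominant $\mu$.
\end{defn}

These properties pass to extensions and direct summands. The module $\nabla(\lambda)$ has parity $d(\lambda)$.

\begin{lem}
\label{lem:expand}
Every $X\in\cD$ is an iterated extension of objects $\nabla(\mu)[-i]$, each occurring $\dim\Hom(\Delta(\mu),X[i])$ times.
\end{lem}

\begin{proof}
Let $\mu$ be a maximal weight of the cohomology of $X$. By (F2), there is a morphism
\[
X\longrightarrow\bigoplus_i H^i(X)_\mu\otimes\nabla(\mu)[-i]
\]
which is bijective on the $\mu$-weight spaces of the cohomology, and hence on $\Hom(\Delta(\mu),-[i])$ for all $i$. By (F1), its cocone has the same groups $\Hom(\Delta(\kappa),-[i])$ as $X$ for $\kappa\neq\mu$. Now induct on the number of dominant weights lying below a weight of the cohomology.
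\end{proof}

\subsection{Sorting weights}
\label{sec:sort}

If $\gamma-\rho$ is a weight, put
\[
I(\gamma)=\RInd_B^G(\gamma-\rho),\qquad D(\gamma)=d(\gamma-\rho).
\]
Note that $D(\lambda+\rho+p\xi)=d(\lambda)+\epsilon(\xi)$. The strong linkage principle \cite[II.6.13]{Jan} and (F2) give
\begin{equation}
\label{linkage}
\Hom(\Delta(\mu),I(\gamma)[i])\neq0\quad\Longrightarrow\quad\mu+\rho\leq\gamma^+.
\end{equation}

We use the rank one step from Demazure's proof of Bott's theorem; see \cite[II.5.2--5.4]{Jan}. Let $\alpha$ be a simple root and $m=\pr{\gamma}{\alpha}$. Derived induction of $\gamma-\rho$ to the minimal parabolic subgroup of $\alpha$ gives zero if $m=0$. If $m<0$, it gives the rank one Weyl module of highest weight $s_\alpha\gamma-\rho$, placed in degree one. This module has dimension $|m|$ and is simple for $|m|\leq p$. Therefore
\begin{equation}
\label{step}
I(\gamma)\cong I(s_\alpha\gamma)[-1]\qquad\text{if }-p\leq m<0.
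\end{equation}
If $-p<m<0$, we also have $D(s_\alpha\gamma)=D(\gamma)+1$. We call $\gamma$ {\em tame} if $\pr{\gamma}{\delta}>-p$ for all positive roots $\delta$.

\begin{lem}
\label{lem:tame}
If $\pr{\gamma}{\delta}\geq-p$ for all $\delta>0$, then $I(\gamma)$ is zero for singular $\gamma$, and is a shift of $\nabla(\gamma^+-\rho)$ otherwise. If $\gamma$ is tame, then $I(\gamma)$ has parity $D(\gamma)$.
\end{lem}

\begin{proof}
Both hypotheses are preserved by reflecting in a simple root with negative pairing. Apply \eqref{step} until $\gamma$ is dominant.
\end{proof}

\begin{example}
Take $G=GL_3$, $p=3$, and normalize $\rho=(2,1,0)$. Adding $p$ to one coordinate gives $(5,1,0)$, $(2,4,0)$ and $(2,1,3)$. The corresponding objects are
\[
\nabla(3,0,0),\qquad\nabla(2,1,0)[-1],\qquad\nabla(1,1,1)[-2].
\]
In type $A$, this operation is the move of one bead on an abacus with $p$ runners. It adds a rim hook of size $p$, and the shift is the leg length. For the role of rim hooks in Ext groups of Schur functors, see~\cite{Cha}.
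\end{example}

The next lemma allows one pairing to be more negative.

\begin{lem}
\label{lem:cross}
Let $\lambda$ be dominant, $\alpha$ simple, $\beta'\in W(\lambda+\rho)$ and $\gamma=\beta'-p\alpha$. Suppose that $\beta'$ is tame, that $0<\pr{\beta'}{\alpha}\leq p$, and that $\pr{\gamma}{\delta}>-p$ for all positive $\delta\neq\alpha$. Then $I(\gamma)$ has parity $D(\gamma)$ at every $\mu\neq\lambda$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:tame}, $I(\beta')$ is a shift of $\nabla(\lambda)$, so it contributes nothing at $\mu\neq\lambda$. Put $a=\pr{\beta'}{\alpha}$. If $a=p$, then $I(\gamma)\cong I(\beta')[-1]$ and we are done.

Let $a<p$. The map from the rank one Weyl module of dimension $2p-a$ to the corresponding induced module has simple kernel and cokernel. Both have dimension $a$ and highest weight $\beta'-\rho$. So $I(\gamma)$ is an iterated extension of $I(s_\alpha\gamma)[-1]$ and two shifts of $I(\beta')$. Finally, $s_\alpha\gamma$ is tame and $D(s_\alpha\gamma)=D(\gamma)+3$.
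\end{proof}

\section{Parity and good filtrations}
\label{sec:parity}

\subsection{Admissible modules}
\label{sec:adm}

For a $B$-module $M$ and dominant $\lambda,\mu$, let
\[
N^i_{\mu,\lambda}(M)=\Ext^i_B(\Delta(\mu),\lambda\otimes M^{(1)})
=\Hom\big(\Delta(\mu),\RInd_B^G(\lambda\otimes M^{(1)})[i]\big).
\]
If $M$ is a $G$-module, this is $\Ext^i_G(\Delta(\mu),\nabla(\lambda)\otimes M^{(1)})$. We call $M$ {\em homogeneous} if $\epsilon$ is constant modulo $2$ on its weights, and we then write $\epsilon(M)$ for that value. Since $\epsilon$ is even on $\Z\Phi$, the modules $\nabla(\nu)$ and $T(\nu)$ are homogeneous.

\begin{defn}
A homogeneous $B$-module $M$ is {\em admissible} if $\RInd_B^G(\lambda\otimes M^{(1)})$ has parity $d(\lambda)+\epsilon(M)$ for every dominant $\lambda$. The group $G$ has {\em property (P)} if every $\nabla(\nu)$ is admissible.
\end{defn}

Theorem~\ref{thm:parity} says that (P) holds for bad primes. If the derived group $G'$ has (P), then so does $G$, because $\Ext_G$ is the space of invariants of the torus $G/G'$ on $\Ext_{G'}$.

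\begin{lem}
\label{lem:closure}
\leavevmode
\begin{enumerate}
\item Direct summands and homogeneous extensions of admissible modules are admissible.
\item The tensor product of an admissible $B$-module and an admissible $G$-module is admissible.
\item A weight $\xi$ with $\pr{\xi}{\delta}\geq-1$ for all $\delta>0$ is admissible. In particular, minuscule $G$-modules are admissible.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is clear. For (2), let $M$ be the $B$-module and $V$ the $G$-module. Expand $\RInd_B^G(\lambda\otimes M^{(1)})$ by Lemma~\ref{lem:expand}, tensor with $V^{(1)}$, and use the tensor identity. In (3), the weight $\lambda+\rho+p\xi$ is tame.
\end{proof}

\subsection{Consequences of admissibility}

In the rest of this section $G$ is semisimple. The next proposition is analogous to the passage from tilting modules to Weyl modules in the proof of the Mirkovi\'c--Vilonen conjecture by Achar and Rider~\cite{AR}. Our argument uses the fact that Steinberg modules split short exact sequences, which is also exploited in~\cite{Cou}.

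\begin{prop}
\label{prop:tilting}
If every $T(\omega_i)$ is admissible, then $G$ has (P).
\end{prop}

\begin{proof}
Every $T(\nu)$ is a summand of a tensor product of the $T(\omega_i)$. Hence all homogeneous tilting modules are admissible.

We claim that if $0\to A\to A'\to C\to0$ is an exact sequence of $G$-modules with $A$ and $A'$ admissible, then $C$ is admissible. Fix $\lambda,\mu$ and write $N^i=N^i_{\mu,\lambda}$. For $S=\St_r$ with $r$ large, (F3) gives
\[
\Ext^1_G(C\otimes S,A\otimes S)=\Ext^1_G(S,C^*\otimes A\otimes S)=0.
\]
So the sequence splits after tensoring with the tilting module $J=S\otimes S^*$.

Let $Q=J/k$. Since $N^{i+1}(k)=0$ for $i\geq0$, the group $N^i(Q)$ is a quotient of $N^i(J)$. This holds for all $\lambda,\mu$, so $Q$ is admissible. All three terms of
\[
0\to A\to A\otimes J\to A\otimes Q\to0
\]
are therefore admissible, with the same $\epsilon$. The connecting maps vanish by parity, and $N^i(A)\to N^i(A\otimes J)$ is injective. By the splitting, $A\to A\otimes J$ factors through $A\to A'$. Thus $N^i(A)\to N^i(A')$ is injective for all $i$. It follows that $N^i(C)$ is a quotient of $N^i(A')$, which proves the claim.

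The kernel of $T(\nu)\to\nabla(\nu)$ has a good filtration with factors $\nabla(\nu')$, $\nu'<\nu$. The proposition follows by induction on $\nu$.
\end{proof}

\begin{prop}
\label{prop:good}
If $G$ has (P), then every $H^j(\mu,\lambda)$ has a good filtration, and
\begin{equation}
\label{mult}
\big(H^j(\mu,\lambda):\nabla(\nu)\big)=\dim N^j_{\mu,\lambda}(\nabla(\nu^*)).
\end{equation}
\end{prop}

\begin{proof}
We drop $\lambda,\mu$ from the notation and induct on $j$. For a $G$-module $Y$, the Lyndon--Hochschild--Serre spectral sequence reads
\[
E_2^{a,b}=H^a(G,H^b\otimes Y)\Longrightarrow N^{a+b}(Y).
\]
Suppose that $Y$ has a good filtration. By induction and (F1), $E_2^{a,b}=0$ for $a>0$ and $b<j$. So the edge map is an isomorphism
\begin{equation}
\label{edge}
N^j(Y)\cong(H^j\otimes Y)^G.
\end{equation}

Let $V$ be an induced module and $Y=V\otimes\St_r\otimes\St_r^*$. By (F3), $H^1(G,H^j\otimes Y)=0$ for large $r$. The modules $V$, $Y$ and $Y/V$ have good filtrations and the same $\epsilon$. They are admissible by (P), so $N^j(Y)\to N^j(Y/V)$ is surjective. By \eqref{edge}, the first map in the exact sequence
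\[
(H^j\otimes Y)^G\to(H^j\otimes Y/V)^G\to H^1(G,H^j\otimes V)\to0
\]
is surjective. Hence $H^1(G,H^j\otimes V)=0$, and $H^j$ has a good filtration by (F1). Taking $Y=\nabla(\nu^*)=\Delta(\nu)^*$ in \eqref{edge} gives \eqref{mult}.
\end{proof}

\section{Parity in characteristic two}
\label{sec:two}

In this section $G$ is semisimple and simply connected, and we prove the following.

\begin{theorem}
\label{thm:two}
If $p=2$, then $G$ has (P).
\end{theorem}

We will show that the total dimension of $N^*_{\mu,\lambda}(\nabla(\nu))$ equals the absolute value of its Euler characteristic. Ext groups commute with field extension, so we work over $\mathbb{F}_2$. Fix dominant $\lambda,\mu,\nu$ and put
\[
\Delta=\Delta(\mu),\quad\nabla=\nabla(\lambda),\quad V=\nabla(\nu),\quad
R^i(Y)=\Ext^i_G(\Delta,\nabla\otimes Y).
\]
By (F1), $R^i(V\otimes V)=0$ for $i>0$. By (F2), $R^i(Y)=0$ for each $Y$ and all large $i$.

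\subsection{Lifting to divided powers}

Let $\sigma$ exchange the factors of $Y\otimes Y$. Let $\Gamma^2Y$ be the kernel of $1+\sigma$ and $\Lambda^2Y$ its image. There are natural exact sequences
\begin{gather}
\label{seq1}
0\to\Lambda^2Y\to\Gamma^2Y\xrightarrow{\ \varphi_Y\ }Y^{(1)}\to0,\\
\label{seq2}
0\to\Gamma^2Y\to Y\otimes Y\to\Lambda^2Y\to0,
\end{gather}
where $\varphi_Y(y\otimes y)=y$. The maps in the next lemma are modelled on the canonical Frobenius splittings of Mathieu~\cite{Mat}.

\begin{lem}
\label{lem:split}
There are $G$-homomorphisms
\begin{gather*}
\iota:\St\otimes\Delta^{(1)}\to\St\otimes\Gamma^2\Delta,\\
\theta_Y:\St\otimes\Gamma^2(\nabla\otimes Y)\to\St\otimes\nabla^{(1)}\otimes\Gamma^2Y,
\end{gather*}
with $\theta_Y$ natural in the $G$-module $Y$, such that
\[
(1\otimes\varphi_\Delta)\,\iota=1,\qquad
(1\otimes1\otimes\varphi_Y)\,\theta_Y=1\otimes\varphi_{\nabla\otimes Y}.
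\]
\end{lem}

\begin{proof}
We have $\St\otimes\Delta^{(1)}=\Delta(\rho+2\mu)$. The highest weight of $\St\otimes\Gamma^2\Delta$ is $\rho+2\mu$, with multiplicity one. This gives $\iota$.

Similarly $\St\otimes\nabla^{(1)}=\nabla(\rho+2\lambda)$. By (F2), there is a unique homomorphism
\[
\pi:\St\otimes\nabla\otimes\nabla\to\St\otimes\nabla^{(1)}
\]
that agrees with $1\otimes\varphi_\nabla$ on the highest weight space. Again by (F2), $\pi$ is symmetric in the two factors $\nabla$, and it agrees with $1\otimes\varphi_\nabla$ on all of $\St\otimes\Gamma^2\nabla$.

Let $\theta_Y$ be the restriction of $\pi\otimes1_{Y\otimes Y}$. It has the stated target because $\pi$ is symmetric. The space $\Gamma^2(\nabla\otimes Y)$ is spanned by the elements $w\otimes w$. Write $w=\sum_i a_i\otimes y_i$. For $s\in\St$, the image of $s\otimes w\otimes w$ under $\theta_Y$ is
\[
\sum_i s\otimes a_i\otimes(y_i\otimes y_i)
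+\sum_{i<j}\pi(s\otimes a_i\otimes a_j)\otimes(y_i\otimes y_j+y_j\otimes y_i).
\]
The map $\varphi_Y$ kills the second sum and sends the first to $s\otimes w$.
\end{proof}

\begin{prop}
\label{prop:lift}
The map $R^j(\Gamma^2V)\to R^j(V^{(1)})$ is surjective for all $j\geq0$.
\end{prop}

\begin{proof}
We apply $\Gamma^2$ to simplicial modules, following Dold and Puppe~\cite{DP}. A simplicial module is identified in $\cD$ with its normalized complex.

Let $K$ be the simplicial vector space whose normalized complex is $\mathbb{F}_2[j]$. Then $K_m$ has as basis the order preserving surjections $[m]\to[j]$. Each degeneracy maps basis elements injectively to basis elements, and for $m>j$ every basis element is degenerate.

Put $\mathbf V=V\otimes K$, and let $E$ be the normalized complex of $\Gamma^2\mathbf V$. The module $\Gamma^2(V\otimes K_m)$ has one summand $\Gamma^2V$ for each basis element of $K_m$, and one summand $V\otimes V$ for each unordered pair of distinct basis elements. The degenerate part is a sum of some of these summands. Hence $E$ lies in homological degrees $j,\dots,2j$, with $E_j=\Gamma^2V$, and $E_m$ is a direct sum of copies of $V\otimes V$ for $m>j$. Since $R^m(V\otimes V)=0$ for $m>0$, the map
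\begin{equation}
\label{bottom}
R^j(\Gamma^2V)\longrightarrow\Hom(\Delta,\nabla\otimes E)
\end{equation}
is surjective.

Now let $x\in R^j(V^{(1)})$. Represent $x$ by a Yoneda extension and apply the Dold--Kan correspondence. This gives maps of simplicial $G$-modules
\[
\Delta\xleftarrow{\ \sim\ }\mathbf P\longrightarrow\nabla\otimes\mathbf V^{(1)}.
\]
The first is a quasi-isomorphism, hence a homotopy equivalence of simplicial vector spaces. So it remains a quasi-isomorphism after applying $\Gamma^2$. We obtain a morphism in $\cD$ from
\begin{multline*}
\St\otimes\Delta^{(1)}\xrightarrow{\ \iota\ }\St\otimes\Gamma^2\Delta
\xleftarrow{\ \sim\ }\St\otimes\Gamma^2\mathbf P\\
\longrightarrow\St\otimes\Gamma^2(\nabla\otimes\mathbf V^{(1)})
\xrightarrow{\ \theta\ }\St\otimes(\nabla\otimes\Gamma^2\mathbf V)^{(1)}.
\end{multline*}
By (F3), it equals $1_{\St}\otimes y^{(1)}$ for some $y:\Delta\to\nabla\otimes E$. By Lemma~\ref{lem:split} and the naturality of $\varphi$, its composite with $1_{\St}\otimes(1\otimes\varphi_{\mathbf V})^{(1)}$ is $1_{\St}\otimes x^{(1)}$. Using (F3) once more, we get $(1\otimes\varphi_{\mathbf V})\,y=x$. Any preimage of $y$ under \eqref{bottom} therefore maps to $x$.
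\end{proof}

\begin{cor}
\label{cor:total}
Let $\sigma$ act on $Z=\Hom_G(\Delta,\nabla\otimes V\otimes V)$ by exchanging the two factors $V$. Then
\[
\sum_i\dim R^i(V^{(1)})=\dim Z^\sigma-\dim(1+\sigma)Z.
\]
\end{cor}

\begin{proof}
Let $g_i=\dim R^i(\Gamma^2V)$ and $l_i=\dim R^i(\Lambda^2V)$. By \eqref{seq1} and Proposition~\ref{prop:lift}, $\dim R^i(V^{(1)})=g_i-l_i$. By \eqref{seq2},
\[
g_0=\dim Z^\sigma,\qquad g_1=l_0-\dim(1+\sigma)Z,\qquad g_{i+1}=l_i\quad(i\geq1).
\]
The sum telescopes.
\end{proof}

\subsection{Reversing a triple tensor product}

If $\nabla$ is placed between the two factors $V$, then $\sigma$ reverses the order of the three factors. Berenstein--Zelevinsky~\cite{BZ} and Stembridge~\cite{Ste} observed that the longest element of the Weyl group acts on canonical bases by signed permutations. The involution used below is also the one behind the crystal commutor of Henriques and Kamnitzer~\cite{HK}. We give the argument in the form that we need.

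\begin{prop}
\label{prop:reversal}
Let $\eta,\zeta,\kappa$ be dominant with $\eta+2\zeta-\kappa\in\Z\Phi$. There is a finite set $\mathcal B$ with an involution $\tau$ such that, over any field,
\[
\Hom_G\big(\Delta(\zeta)\otimes\Delta(\eta)\otimes\Delta(\zeta),\nabla(\kappa)\big)
\]
has a basis indexed by $\mathcal B$ on which the exchange $\sigma$ of the outer factors acts as $(-1)^{\hgt(\eta+2\zeta-\kappa)}\tau$.
\end{prop}

\begin{proof}
Let $\mathbf U$ be the quantized enveloping algebra over $\mathbb Q(v)$, and $\Lambda_\kappa$ its simple module of highest weight $\kappa$. Let $\omega$ be the involution of $\mathbf U$ that exchanges $E_i$ with $F_{i^*}$, where $\alpha_{i^*}=\alpha_i^*$, and acts by $w_0$ on the Cartan part. It reverses the coproduct. We use the following results of Lusztig~\cite{Lus}.

\begin{enumerate}
\item[(a)] The module $\Lambda_\kappa$ has a linear involution $r_\kappa$ that permutes its canonical basis and satisfies $r_\kappa(ux)=\omega(u)r_\kappa(x)$. This is 21.1.2 there, combined with the diagram automorphism $i\mapsto i^*$.

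\item[(b)] A tensor product of based modules is based, compatibly with associativity (27.3). Its bar involution is defined by the quasi-$R$-matrix. Its basis consists of the unique bar invariant elements congruent to the tensors $b\otimes b'$ modulo $v^{-1}$. It spans the same $\Z[v^{\pm1}]$-lattice as these tensors.

\item[(c)] In a based module $M$, let $M[\geq\kappa]$ and $M[>\kappa]$ be the sums of the isotypic components with highest weight $\geq\kappa$ and $>\kappa$. Both are spanned by basis elements. Their quotient is a direct sum of copies of $\Lambda_\kappa$ as a based module (27.1.7, 27.1.8).
\end{enumerate}

On $M=\Lambda_\zeta\otimes\Lambda_\eta\otimes\Lambda_\zeta$, define the involution
\[
r(x\otimes y\otimes z)=r_\zeta z\otimes r_\eta y\otimes r_\zeta x.
\]
It satisfies $r(um)=\omega(u)r(m)$. By its uniqueness, the quasi-$R$-matrix is fixed by $\omega\otimes\omega$ followed by the flip. So $r$ commutes with the bar involution, and by (a) and (b) it permutes the basis of $M$.

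Write $M[\geq\kappa]/M[>\kappa]=\mathbb Q(v)^{\mathcal B}\otimes\Lambda_\kappa$ as in (c). On this quotient, $r\circ(1\otimes r_\kappa)$ is a module automorphism that permutes the basis. Hence $r=\tau\otimes r_\kappa$ for an involution $\tau$ of $\mathcal B$.

Now put $v=1$ and work over $\mathbb C$. The automorphism $\omega$ of the Lie algebra acts by $w_0$ on the Cartan subalgebra, so it is conjugation by some $g\in G(\mathbb C)$. By Schur's lemma, $g$ acts on $\Lambda_\kappa$ as $c(\kappa)r_\kappa$ for a nonzero scalar $c(\kappa)$. Applying $g$ to a tensor product of highest weight vectors shows that $c(\kappa+\kappa')=c(\kappa)c(\kappa')$. So $c$ extends to a character of the weight lattice. On $M$ we have $\sigma g=c(\eta+2\zeta)\,r$. Therefore
\begin{equation}
\label{sigma}
\sigma=c(\eta+2\zeta-\kappa)\,\tau\otimes1\qquad\text{on }M[\geq\kappa]/M[>\kappa].
\end{equation}
Take $\eta=0$, $\zeta=\omega_i$ and $\kappa=2\omega_i-\alpha_i$. This component has multiplicity one and lies in the exterior square. Thus $c(\alpha_i)=-1$, and the scalar in \eqref{sigma} is the stated sign.

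At $v=1$, the basis of $M$ spans the tensor product of the integral Weyl modules. By (c), identity \eqref{sigma} holds on an integral subquotient $\Z^{\mathcal B}\otimes\Delta_\Z(\kappa)$. The submodule below it and the quotient above it are filtered by Weyl modules other than $\Delta_\Z(\kappa)$. Change the base to the given field and apply $\Hom_G(-,\nabla(\kappa))$. The result follows from (F1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
We may assume that $\lambda+2\nu-\mu\in\Z\Phi$, since otherwise all $R^i(V^{(1)})$ vanish. Put $t=\hgt(\lambda+2\nu-\mu)$. By duality, Proposition~\ref{prop:reversal} with $(\eta,\zeta,\kappa)=(\lambda^*,\nu^*,\mu^*)$ describes the action of $\sigma$ on $Z$. Let $f$ be the number of fixed points of $\tau$. Corollary~\ref{cor:total} gives
\[
\sum_i\dim R^i(V^{(1)})=f.
\]
The alternating sum is the coefficient of $\chi(\mu)$ in $\chi(\lambda)\,\psi^2\chi(\nu)$. Over $\mathbb C$, $\psi^2\chi(\nu)$ is the character of $S^2V$ minus that of $\Lambda^2V$. So this coefficient is the trace of $\sigma$ on the complex version of $Z$, and
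\[
\sum_i(-1)^i\dim R^i(V^{(1)})=(-1)^tf.
\]
Hence $R^i(V^{(1)})=0$ unless $i\equiv t\pmod2$.

It remains to identify $t$ when $f\neq0$. Brauer's formula
\begin{equation}
\label{brauer}
\chi(\lambda)\,\psi^p\chi(\nu)=\sum_\xi\dim V_\xi\;\chi(\lambda+p\xi)
\end{equation}
then shows that $\mu+\rho\in W(\lambda+\rho+2\xi)$ for some weight $\xi$. So $\lambda+\rho$ and $\mu+\rho$ have odd pairing with the same number $o$ of positive coroots. We have $2d(\lambda)=\epsilon(\lambda+\rho)-o$, and likewise for $\mu$. Since $2t=\epsilon(\lambda+2\nu-\mu)$, it follows that $t=d(\lambda)-d(\mu)+\epsilon(\nu)$.
\end{proof}

\section{Parity for the odd bad primes}
\label{sec:odd}

In this section $p$ is odd, $G$ is simple and simply connected, and $\beta=\lambda+\rho$ for a dominant weight $\lambda$. We verify the hypothesis of Proposition~\ref{prop:tilting}. The strategy of starting from minuscule and quasi-minuscule modules comes from Arkhipov--Bezrukavnikov~\cite{AB} and Juteau--Mautner--Williamson~\cite{JMW}. We will often use the bound $\pr{\beta}{\delta}\geq\hgt(\delta^\vee)$ for $\delta>0$. Because $p$ is small, it leaves very few weights that are not tame.

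\subsection{Levi subgroups}

\begin{lem}
\label{lem:generate}
Let $L$ be a standard Levi subgroup, and suppose that $T(\omega_i)$ is admissible. Assume one of the following.
\begin{enumerate}
\item[(a)] $L$ has type $A_{r-1}$ with $r<p$, and $i$ is an end node of $L$. Put $\eta=r\omega_i$.
\item[(b)] $T(\omega_{i'})$ is admissible, and $T_L(\omega_i)$, $T_L(\omega_{i'})$ are minuscule modules of dimension prime to $p$ that are dual over the derived group of $L$. Put $\eta=\omega_i+\omega_{i'}$.
\end{enumerate}
Let $\kappa\in\eta+\Z\Phi_L$ be the weight orthogonal to $\Phi_L$. Then $T(\kappa)$ is admissible.
\end{lem}

\begin{proof}
Let $Y$ be $T(\omega_i)^{\otimes r}$ in case (a) and $T(\omega_i)\otimes T(\omega_{i'})$ in case (b). Consider the truncation to the weights in $\eta+\Z\Phi_L$. It sends a summand $T(\kappa')$ of $Y$ to $T_L(\kappa')$ if $\kappa'$ lies in this coset, and to zero otherwise~\cite[Proposition~1.5]{Don}. It sends $Y$ to the corresponding tensor product for $L$. That product has the one dimensional summand $T_L(\kappa)$, given by the top exterior power in case (a) and by the trace in case (b). So $T(\kappa)$ is a summand of $Y$.
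\end{proof}

Case (a) with $r=2$ gives $\kappa=2\omega_i-\alpha_i$.

\begin{prop}
\label{prop:ABD}
The groups of types $A_n$, $B_n$ and $D_n$ have (P).
\end{prop}

\begin{proof}
In type $A_n$ all fundamental weights are minuscule. In type $B_n$, the weight $\omega_n$ is minuscule. For $1\leq m<n$, apply Lemma~\ref{lem:generate}(b) to the spin module of the Levi subgroup on the last $m$ nodes. This gives $\omega_{n-m}$. In type $D_n$, the weights $\omega_{n-1},\omega_n$ are minuscule and $\omega_{n-2}=2\omega_n-\alpha_n$. For $3\leq m<n$, a half-spin module of the Levi subgroup on the last $m$ nodes and its dual give $\omega_{n-m}$. All these dimensions are powers of $2$. Now use Proposition~\ref{prop:tilting}.
\end{proof}

\begin{lem}
\label{lem:levi}
Let $L$ be a standard Levi subgroup with (P), and let $V=\nabla(\nu)$. Then $\nabla(\lambda)\otimes V^{(1)}$ is an iterated extension of objects $I(\gamma)[-i]$ with
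\[
\gamma=w(\beta+p\xi),\qquad i\equiv D(\gamma)+d(\lambda)+\epsilon(\nu)\pmod2.
\]
Here $\xi$ is a weight of $V$, $w\in W_L$, and $\pr{\gamma}{\delta}>0$ for all $\delta\in\Phi_L^+$.
\end{lem}

\begin{proof}
Let $P\supset B$ be the parabolic subgroup with Levi factor $L$. As a $P$-module, $V$ is filtered by $L$-modules $V'$, one for each coset of $\Z\Phi_L$. They are summands of $V|_L$, so they are admissible for $L$. By Lemma~\ref{lem:expand}, $\nabla_L(\lambda)\otimes V'^{(1)}$ is an iterated extension of objects $\nabla_L(\gamma-\rho)[-i]$ with
\[
i\equiv d_L(\gamma-\rho)+d_L(\lambda)+\epsilon_L(V').
\]
For each $\gamma$ these shifts have the same parity, so they do not cancel in the character. By \eqref{brauer} for $L$, each $\gamma$ that occurs has the stated form.

The group $W_L$ permutes $\Phi^+\setminus\Phi_L$. Hence
\[
D(\gamma)-d_L(\gamma-\rho)=d(\lambda)-d_L(\lambda)+\epsilon(\xi)-\epsilon_L(\xi),
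\]
which gives the congruence for $i$. Finally, apply $\RInd_P^G$.
\end{proof}

In Lemma~\ref{lem:levi}, a tame $\gamma$ contributes the desired parity. Moreover, $\gamma$ is tame unless $\pr{\beta+p\xi}{\delta}\leq-p$ for some $\delta\in\Phi^+\setminus\Phi_L$.

\begin{lem}
\label{lem:C3}
For $p=3$, the group of type $C_3$ has (P).
\end{lem}

\begin{proof}
The weight $\omega_1$ is minuscule and $\omega_2=2\omega_1-\alpha_1$. The only dominant weight below $\omega_3$ is $\omega_1$. So it is enough to show that $\nabla(\omega_3)$ is admissible. In the usual coordinates its weights are $(\pm1,\pm1,\pm1)$ and $\pm e_i$, the positive coroots are $e_i$ and $e_i\pm e_j$ for $i<j$, and $\rho=(3,2,1)$.

Apply Lemma~\ref{lem:levi} with $L$ of type $A_2$. The positive coroots outside $L$ are $e_i$ and $e_i+e_j$. So $\gamma$ is tame unless $\beta=(b,2,1)$ with $b\geq3$ and $\xi=(\pm1,-1,-1)$. In that case all pairings are at least $-3$. By Lemma~\ref{lem:tame}, parity can fail only at
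\[
\mu+\rho=(b+3,2,1),\qquad\text{or}\qquad\mu+\rho=(b-3,2,1)\text{ with }b\geq6.
\]

For these $\beta$ and $\mu$, apply Lemma~\ref{lem:levi} with $L$ of type $C_2=B_2$ instead. The positive coroots outside $L$ are $e_1$ and $e_1\pm e_j$. Now $\gamma$ is tame unless $\xi_1=-1$ and $b\leq5$. In that case $\mu+\rho=(b+3,2,1)$, while all coordinates of $\gamma^+$ are at most $5$. By \eqref{linkage}, $I(\gamma)$ contributes nothing at $\mu$.
\end{proof}

\subsection{Modules whose highest weight is a root}

We consider the modules $V=\nabla(\theta)$ in Table~\ref{tab:cases}. Here $L$ is the Levi subgroup obtained by deleting the node $j$, and $K$ is a set of nodes that will be used later. In simply laced types we regard all roots as short. Then $\theta$ is the highest short root, except in the third row, where it is the highest root.

\begin{table}[htbp]
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
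$G$ & $p$ & $\theta$ & $j$ & type of $L$ & $K$ & type of $K$\\
\hline
$G_2$ & $3$ & $\omega_1$ & $1$ & $A_1$ & $\{1\}$ & $A_1$\\
$F_4$ & $3$ & $\omega_4$ & $4$ & $B_3$ & $\{3,4\}$ & $A_2$\\
$F_4$ & $3$ & $\omega_1$ & $4$ & $B_3$ & $\{2,3,4\}$ & $C_3$\\
$E_6$ & $3$ & $\omega_2$ & $6$ & $D_5$ & $\{4,5,6\}$ & $A_3$\\
$E_7$ & $3$ & $\omega_1$ & $7$ & $E_6$ & $\{5,6,7\}$ & $A_3$\\
$E_8$ & $3,5$ & $\omega_8$ & $8$ & $E_7$ & $\{4,5,6,7,8\}$ & $A_5$\\
\hline
\end{tabular}
\medskip
\caption{The modules treated directly.}
\label{tab:cases}
\end{table}

\begin{lem}
\label{lem:off}
In each row of Table~\ref{tab:cases}, $\nabla(\lambda)\otimes V^{(1)}$ has parity $d(\lambda)$ at every $\mu\neq\lambda$.
\end{lem}

\begin{proof}
\textbf{Case 1}: $\theta$ is short.

Filter $V$ by its weights. The zero weight and the positive short roots are admissible by Lemma~\ref{lem:closure}(3). For a positive short root $\alpha$, the weight $\beta-p\alpha$ has pairing $>-p$ with every positive coroot other than $\alpha^\vee$. So it is tame unless $\pr{\beta}{\alpha}\leq p$, which we now assume.

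If $\alpha$ is not simple, some simple reflection lowers its height by one. Hence there is a product $w$ of $\hgt(\alpha)-1$ simple reflections with $w\alpha$ simple. Consider the sum $\epsilon(\alpha)=2\hgt(\alpha)$. The terms $\pr{\alpha}{\delta}$ with $s_\alpha\delta>0$ add up to zero. The other terms equal $1$, except that $\delta=\alpha$ gives $2$. So $\ell(s_\alpha)=2\hgt(\alpha)-1$, and the expression $s_\alpha=w^{-1}s_{w\alpha}w$ is reduced.

It follows that each $\delta>0$ with $w\delta<0$ satisfies $s_\alpha\delta<0$ and $\delta\neq\alpha$. For such $\delta$ we have $\pr{\alpha}{\delta}=1$, and $\alpha^\vee-\delta^\vee$ is a positive coroot. Therefore
\[
0<\pr{\beta}{\delta}<p,\qquad-p<\pr{\beta-p\alpha}{\delta}<0.
\]
Thus $w\beta$ is tame. With $\gamma=w(\beta-p\alpha)$, repeated use of \eqref{step} gives
\[
I(\beta-p\alpha)\cong I(\gamma)[-\ell(w)],\qquad D(\gamma)=D(\beta-p\alpha)+\ell(w).
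\]
Lemma~\ref{lem:cross} applies to $\gamma=w\beta-p\,w\alpha$, and this finishes the case.

\medskip
\noindent
\textbf{Case 2}: $G=F_4$ and $\theta=\omega_1$.

Apply Lemma~\ref{lem:levi} to the Levi subgroup of type $C_3$, which has (P) by Lemma~\ref{lem:C3}. Let $\Psi$ be its root system. Suppose that $\gamma=w(\beta+3\xi)$ is not tame. Then some $\alpha\in\Phi^+\setminus\Psi$ has $\pr{\xi}{\alpha}=-2$ and $\pr{\beta}{\alpha}\leq3$. The short positive roots outside $\Psi$ have coroots of height at least $5$. So $\alpha$ is long and $\xi=-\alpha$. In particular, $w\alpha$ is the only positive root whose coroot has pairing $\leq-3$ with $\gamma$.

The root $\alpha$ is not the highest root, whose coroot has height $8$. So $\alpha_1^\vee$ has coefficient $1$ in $\alpha^\vee$ and in $w\alpha^\vee$. As $\gamma$ is dominant for $\Psi$, we get $\langle\gamma,\alpha_1^\vee\rangle\leq\langle\gamma,w\alpha^\vee\rangle\leq-3$. Hence $w\alpha=\alpha_1$.

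If $\delta>0$ and $w\delta<0$, then $\delta\in\Psi$ and $\pr{\beta-3\alpha}{\delta}<0$. So $\pr{\alpha}{\delta}>0$, and $\alpha^\vee-\delta^\vee$ is a coroot. It is positive because it involves $\alpha_1^\vee$. Therefore $\pr{\beta}{\delta}<3$. This shows that $w\beta$ is tame, and Lemma~\ref{lem:cross} applies to $\gamma=w\beta-3\alpha_1$.
\end{proof}

It remains to consider $\mu=\lambda$. We abbreviate $N^i=N^i_{\lambda,\lambda}$.

\begin{lem}
\label{lem:diag}
\leavevmode
\begin{enumerate}
\item For a positive root $\alpha$, we have $N^*(\alpha)=0$. If $\hgt(\alpha^\vee)>p$, then also $N^*(-\alpha)=0$.
\item Let $L'$ be a standard Levi subgroup and $M$ a $B$-module with weights in $\Z\Phi_{L'}$. If $M$ is admissible for $L'$, then $N^i(M)=0$ for odd $i$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertion follows from (F2). If $N^*(-\alpha)\neq0$, then \eqref{linkage} gives $|\beta|\leq|\beta-p\alpha|$ for a $W$-invariant Euclidean norm. This inequality is equivalent to $\pr{\beta}{\alpha}\leq p$, which proves (1).

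The groups $N^i(M)$ are computed by the weight zero part of the Hochschild complex
\[
\Delta(\lambda)^*\otimes\lambda\otimes M^{(1)}\otimes k[U]^{\otimes\bullet}.
\]
All weights of $\Delta(\lambda)^*\otimes\lambda$ and of $k[U]$ are $\geq0$. So only their weights in $\Z\Phi_{L'}$ contribute. The part of $\Delta(\lambda)$ with weights in $\lambda+\Z\Phi_{L'}$ is $\Delta_{L'}(\lambda)$~\cite[II.5.21]{Jan}. Hence restriction identifies this complex with the one for $L'$, which proves (2).
\end{proof}

\begin{prop}
\label{prop:roots}
In each row of Table~\ref{tab:cases}, if $L$ has (P), then $V$ is admissible.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:off}, we must show that $N^i(V)=0$ for odd $i$. Let $f_i$ be the root vector of $-\alpha_i$. The divided powers of the $f_i$ generate the distribution algebra of $U$.

The dimension of $V_0$ is the number of simple roots that are weights of $V$, and $\alpha_j$ is one of them. The nonzero weights have multiplicity one. So there is a nonzero $z\in V_0$ with $f_iz=0$ for all $i\neq j$. Higher divided powers kill $z$ for weight reasons. Thus $z$ is fixed by $B\cap L$, and hence by $L$. Since $V^U$ is the lowest weight space, $f_jz\neq0$.

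Write $V=V^+\oplus V^\circ\oplus V^-$ according to the sign of the coefficient of $\alpha_j$. We have a chain of $B$-submodules
\[
M:=kz\oplus V^-\ \subset\ V^\circ\oplus V^-\ \subset\ V.
\]
The weights of the top quotient are positive roots, so $N^*$ vanishes on it. The middle quotient $V^\circ/kz$ has a good filtration over $L$ by (F1). By (P) for $L$ and Lemma~\ref{lem:diag}(2), it contributes only in even degrees.

It remains to treat $M$. Let $L_K$ be the Levi subgroup on the nodes $K$, with root system $\Phi_K$. Let $M'$ be the quotient of $M$ by the weight spaces outside $\Z\Phi_K$. Each discarded weight is $-\alpha$ for a root $\alpha$ whose support contains $j$ and a node outside $K$. From the Dynkin diagrams, $\hgt(\alpha^\vee)\geq4$ in the first five rows and $\hgt(\alpha^\vee)\geq6$ in the last. In the first two rows this uses that $\alpha$ is short. By Lemma~\ref{lem:diag}(1), $N^*(M)=N^*(M')$.

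The module $\nabla_{L_K}(\omega_j)$ is the natural module of type $A$ or $C_3$. We claim that
\begin{equation}
\label{chain}
M'\cong(-\omega_j)\otimes\nabla_{L_K}(\omega_j)
\end{equation}
over $B\cap L_K$. Both sides have the same weights, each with multiplicity one. These weights form a chain starting with $0,-\alpha_j$, in which consecutive terms differ by a simple root. Higher divided powers of the $f_i$ act as zero on both sides. So it is enough to check that in $M'$ each weight space is mapped onto the next by the relevant $f_i$. For the first step this is $f_jz\neq0$. Each later step lies in an $\alpha_i$-string of weights of $V$ that avoids $0$. Such a string spans an $SL_2$-module of dimension $2$ or $3$, which is simple because $p\geq3$. This proves \eqref{chain}.

The weight $\omega_j$ is minuscule for $L_K$. By Lemma~\ref{lem:closure}, the right side of \eqref{chain} is admissible for $L_K$. Lemma~\ref{lem:diag}(2) now gives $N^i(M')=0$ for odd $i$.
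\end{proof}

\subsection{Proofs of the main results}
\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
The case $p=2$ is Theorem~\ref{thm:two}. For $p=3$ we treat $G_2,F_4,E_6,E_7,E_8$ in this order. For $p=5$ we treat $E_7$ and then $E_8$. At each stage the subgroup $L$ in Table~\ref{tab:cases} has (P), either by Proposition~\ref{prop:ABD} or by the previous stage. So the modules $\nabla(\theta)$ in the table are admissible by Proposition~\ref{prop:roots}.

The only dominant weight below the highest short root is $0$. In type $F_4$, the dominant weights below $\omega_1$ are $\omega_4$ and $0$. Hence the modules $T(\theta)$ are admissible too. By Proposition~\ref{prop:tilting}, it remains to reach the other fundamental weights with Lemma~\ref{lem:generate}.

In type $G_2$, we have $\omega_2=2\omega_1-\alpha_1$. In type $F_4$, we have $\omega_2=2\omega_1-\alpha_1$ and $\omega_3=2\omega_4-\alpha_4$. In type $E_6$, the weights $\omega_1$ and $\omega_6$ are minuscule, and $\omega_3,\omega_4,\omega_5$ equal $2\omega_i-\alpha_i$ for $i=1,2,6$ respectively.

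In type $E_n$ with $n=7,8$, we start from $\omega_n$. It is minuscule for $n=7$ and appears in Table~\ref{tab:cases} for $n=8$. We then apply Lemma~\ref{lem:generate} in the order shown below.

\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|l|c|c|l|}
\hline
new weight & factors & nodes of the Levi & case of the lemma\\
\hline
$\omega_{n-1}$ & $\omega_n$ & $n$ & (a), $r=2$\\
$\omega_1$ & $\omega_n,\omega_n$ & $2,\dots,n$ & (b), dimension $2n-2$\\
$\omega_3$ & $\omega_1$ & $1$ & (a), $r=2$\\
$\omega_2$ & $\omega_1,\omega_n$ & $1,3,4,\dots,n$ & (b), dimension $n$\\
$\omega_4$ & $\omega_2$ & $2$ & (a), $r=2$\\
$\omega_5$ ($p=3$) & $\omega_1,\omega_2$ & $1,2,3,4$ & (b), dimension $5$\\
$\omega_5$ ($p=5$) & $\omega_n$ & $6,\dots,n$ & (a), $r=n-4$\\
$\omega_6$ ($n=8$, $p=3$) & $\omega_1,\omega_1$ & $1,\dots,5$ & (b), dimension $10$\\
$\omega_6$ ($n=8$, $p=5$) & $\omega_8$ & $7,8$ & (a), $r=3$\\
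\hline
\end{tabular}
\end{center}

\noindent
The conditions on $p$ hold in every row, except in the second row when $n=7$ and $p=3$. In that case $\omega_1$ is supplied by Table~\ref{tab:cases}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:parity}, $G$ has (P). Now apply Proposition~\ref{prop:good}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mult}]
By \eqref{mult},
\[
\big(H^i(\mu,\lambda):\nabla(\nu)\big)
=\dim\Ext^i_G\big(\Delta(\mu)\otimes\Delta(\nu)^{(1)},\nabla(\lambda)\big).
\]
By (F1), the alternating sum of the right side over $i$ is $c^\lambda_{\mu,\nu}$. Since $\epsilon(\nu^*)=\epsilon(\nu)$, Theorem~\ref{thm:parity} shows that all nonzero terms have $i\equiv d(\lambda)+d(\mu)+\epsilon(\nu)\pmod 2$. Both assertions follow.
\end{proof}

\end{document}
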